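\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\eps}{\varepsilon}
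\newcommand{\om}{\omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\title{Open sets of flows without physical measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected manifold of dimension at least three carries a non-empty $C^2$-open set of vector fields whose time averages diverge on an open set of full Lebesgue measure. None of these vector fields has a physical measure. Hence Palis' conjecture on the density of systems with physical measures fails for flows in every $C^r$ topology with $r\ge2$, already in dimension three. This also solves Takens' last problem for an open set of flows and for almost every initial condition.

The examples have a saddle-focus whose two separatrices are infinitely renormalizable. This property is robust because the doubling renormalization operator has an attracting periodic orbit. In dimension at least four we obtain partially hyperbolic attracting sets which robustly support no physical measure.
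\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

The statistical description of a dissipative flow $\phi_t$ on a compact manifold $M$ starts from the averages $T^{-1}\int_0^T\delta_{\phi_t(x)}\,dt$. The \emph{basin} of an invariant probability measure $\mu$ is the set of points $x$ for which these averages converge weakly to $\mu$, and $\mu$ is \emph{physical} if its basin has positive volume. A point whose averages do not converge has \emph{historic behavior}, in the terminology of Ruelle~\cite{Ru}.

Physical measures have been constructed under weaker and weaker forms of hyperbolicity: for Axiom~A flows~\cite{BR}, for singular-hyperbolic and sectional-hyperbolic attractors~\cite{APPV,LY}, and for diffeomorphisms with a non-uniformly expanding center~\cite{ABV}. Araujo, Salgado and Sousa~\cite{ASS} characterized the partially hyperbolic attracting sets with slow recurrence to equilibria that carry hyperbolic physical measures, by means of non-uniform sectional expansion.

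This line of work is guided by the global conjecture of Palis~\cite{Pa}. It predicts that every system can be $C^r$-approximated by one with finitely many attractors, which support physical measures and attract almost every point. In particular, having at least one physical measure should be a dense property. In the opposite direction, Takens~\cite{Ta08} asked whether there are persistent classes of smooth systems with historic behavior on a set of positive volume.

Several systems without time averages are known. The classical one is Bowen's eye~\cite{Ta94}, a partially hyperbolic version of which appears in~\cite{ASS}. It depends on saddle connections, which are broken by small perturbations. There are also quadratic maps~\cite{HK} and infinitely renormalizable Lorenz maps~\cite{MW} without physical measures, further examples within special families~\cite{AG,CL,Tal}, and a recent partially hyperbolic counterexample to Viana's conjecture~\cite{NE}. Following Colli and Vargas~\cite{CV}, Kiriki and Soma~\cite{KS} found historic wandering domains for a \emph{dense} subset of the Newhouse domain; see also~\cite{BB23}, and~\cite{LR} for three-dimensional flows. The version of the finitude conjecture for generic parametrized families was disproved by Berger~\cite{Be} and, for $C^\infty$ maps, by Berger and Biebler~\cite{BB26}. All these results are compatible with the density of systems having physical measures.

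Here we show that this density fails. We construct an \emph{open} set of flows for which \emph{almost every} point has historic behavior.

\subsection{Statements of the results}

Let $M$ be a connected compact smooth manifold without boundary, and let $\fX^r(M)$ be the space of $C^r$ vector fields on $M$ with the $C^r$ topology. We write $\phi_t$ for the flow of $G\in\fX^r(M)$. A \emph{trapping region} is a compact submanifold of codimension zero along whose boundary $G$ points inward.

\subsubsection{Robust absence of physical measures}

\begin{maintheorem}\label{mthm:global}
If $\dim M\ge3$, there are a non-empty open set $\cU\subset\fX^2(M)$ and a continuous function $\varphi:M\to\RR$ with the following property. For every $G\in\cU$, the averages
\[
\frac1T\int_0^T\varphi(\phi_tx)\,dt
\]
have no limit as $T\to\infty$, for all $x$ in an open subset of $M$ of full volume. In particular, no $G\in\cU$ has a physical measure.
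\end{maintheorem}

Since $\cU$ contains $C^\infty$ vector fields, we obtain at once the following.

\begin{maincorollary}\label{mcor:palis}
If $\dim M\ge3$ and $2\le r\le\infty$, the vector fields admitting a physical measure are not dense in $\fX^r(M)$.
\end{maincorollary}

The dimension cannot be lowered, because Morse--Smale vector fields are dense on orientable surfaces~\cite{Pe}.

\subsubsection{Saddle-foci and partial hyperbolicity}

Theorem~\ref{mthm:global} follows from a local statement.

\begin{maintheorem}\label{mthm:local}
There are a compact region $U\subset\RR^3$, a continuous function $\varphi$ on $U$ and a non-empty $C^2$-open set of vector fields on $U$ such that, for each of them, $U$ is a trapping region, the only equilibrium in $U$ is a hyperbolic saddle-focus, and the time averages of $\varphi$ diverge on an open subset of $U$ of full volume.
\end{maintheorem}

By the Weierstrass theorem, this applies to a non-empty open set of polynomial vector fields of any sufficiently large degree.

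Recall that an attracting set is \emph{partially hyperbolic} if it has a dominated splitting $E^s\oplus E^{cu}$ with $E^s$ uniformly contracted. The next result shows that the expansion hypotheses of~\cite{ASS} cannot be replaced by a genericity or density assumption.

\begin{maincorollary}\label{mcor:ph}
If $\dim M\ge4$, the set $\cU$ can be chosen so that each $G\in\cU$ has a partially hyperbolic attracting set, with $\dim E^{cu}=3$ and hyperbolic equilibria, which attracts almost every point of $M$ and supports no physical measure.
\end{maincorollary}

\subsection{Comments}

\subsubsection{Idea of the proof}

Near a saddle-focus with eigenvalues $1$ and $-\rho\pm i\om$, a return map is modelled on $x\mapsto F(x^\rho\cos(\om\log x))$, as in the work of Shilnikov~\cite{Sh}. Passing to the second iterate and rescaling defines a renormalization operator acting on $F$, in the manner of Feigenbaum~\cite{Fe} and Coullet--Tresser~\cite{CT}; see~\cite{HKN} for doubling cascades of homoclinic orbits. Such operators usually have an unstable direction. We show that, for suitable $\om$ close to $0$ and $\rho$ close to $1$, ours has an \emph{attracting} periodic orbit. We work near an affine map, as Collet, Eckmann and Lanford~\cite{CEL} did for unimodal maps, and we continue the orbit from a singular limit, in the spirit of~\cite{AA}.

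We attach this structure to both separatrices. A trajectory which comes close to the stable manifold at the $k$th scale then makes $2^k$ consecutive turns along one separatrix. If it descends through the scales while switching sides, its averages oscillate. A competition between two sides of a singularity also underlies the examples in~\cite{MW}.

It remains to show that almost every trajectory does this. The danger is that a fold of the return map sends a set of positive volume to linger on one side. We exclude it by arranging that all folds, at all scales, fall into one wandering open set. The trajectories which miss that set are then expanded enough to form a null set.

\subsubsection{Questions}

The construction uses an equilibrium and more than one derivative, which leaves two natural questions.

\begin{question}
Does Theorem~\ref{mthm:global} hold for non-singular flows in dimension three?
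\end{question}

\begin{question}
Does a $C^1$-generic vector field on a closed manifold have a physical measure?
\end{question}

\subsection{Organization of the text}

Section~\ref{sec:aux} contains auxiliary results. In Section~\ref{sec:cycle} we find the attracting cycle, and in Section~\ref{sec:flows} we use it to build an open set of infinitely renormalizable flows. In Section~\ref{sec:trap} we construct the wandering trap, and in Section~\ref{sec:null} we show that almost every trajectory enters it. The main results are proved in Section~\ref{sec:proofs}.

\section{Auxiliary results}\label{sec:aux}

\subsection{Notation}

The number $\om>0$ is always small and $\rho=1+O(\om^3)$. We put
\[
\nu=\rho+i\om,\qquad L=\frac{\pi}{2\om},\qquad s=e^{-2L},\qquad
\ell=\log\frac1\om,\qquad g(x)=\Re x^\nu=x^\rho\cos(\om\log x).
\]
Then $s^\nu=-s^\rho$, so $g(sx)=-s^\rho g(x)$. Also $x^{\rho-1}=1+O(\om^2)$ for $s\le x\le1/s$. Unless we say otherwise, constants $C$ and those implicit in $O(\cdot)$ do not depend on $\om$ and may change from line to line.

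\subsection{Linearization}

Let $Y_\nu$ be the vector field $\dot z=z$, $\dot w=-\nu w$ on $\RR\times\CC$, and let $\cC=\{|z|\le1,\ |w|\le1\}$. The next lemma is a version of Hartman's theorem~\cite{Ha,Ne}. We prove it because we need a fixed H\"older exponent and continuity with respect to the vector field.

\begin{lemma}\label{le:lin}
Fix $\nu$. If $G$ is $C^2$-close to $Y_\nu$ on a neighborhood of $\cC$, there is a chart near $\cC$, which is $C^{1.3}$-close to the identity, conjugating the flow of $G$ to that of $\lambda Y_{\nu'}$ for some $(\lambda,\nu')$ close to $(1,\nu)$.
\end{lemma}

\begin{proof}
Extend $G$ to $\RR^3$ as a $C^2$-small perturbation of $Y_\nu$ and work on a fixed large ball. After an affine change close to the identity, $G(0)=0$ and $A=DG(0)$ is the matrix of $\lambda Y_{\nu'}$. Let $f=\phi_1$ and $e^A=\operatorname{diag}(\mu_u,\mu_s)$. The stable and unstable manifolds are $C^2$-close to the coordinate subspaces. On each of them $f$ or $f^{-1}$ is a contraction with conformal linear part, so the Koenigs limit linearizes it by a map $C^2$-close to the identity. After a $C^2$ change of coordinates and a cut-off, we may therefore assume that $f=e^A+Q$ globally, where $Q$ vanishes on $\{z=0\}\cup\{w=0\}$ and $\eta=\|Q\|_{C^2}$ is small.

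Then $|Q|\le\eta|w|$ and $|w\circ f^k|\le(|\mu_s|+\eta)^k|w|$, while $\|Df^k\|^2+\|D^2f^k\|\le C(\mu_u+\eta)^{2k}$. On a bounded set, the $k$th term of the series
\[
\lim_k\mu_u^{-k}\,z\circ f^k=z+\sum_{k\ge0}\mu_u^{-k-1}\,z\circ Q\circ f^k
\]
thus has $C^0$ norm at most $C\eta e^{-1.98k}$ and $C^2$ norm at most $C\eta e^{1.02k}$. By interpolation, its $C^{1.3}$ norm is at most $C\eta e^{-0.03k}$. The same argument applies to $\lim\mu_s^k\,w\circ f^{-k}$. The two limits form a map $\Xi$, which is $C^{1.3}$-close to the identity and satisfies $\Xi\circ f=e^A\Xi$. Finally $\int_0^1e^{-tA}\,\Xi\circ\phi_t\,dt$ conjugates the flows near $\cC$.
\end{proof}

\subsection{Completion of a trapping region}

\begin{lemma}\label{le:complete}
Let $U\subset M$ be a non-empty trapping region for a smooth vector field defined on $U$. The field extends smoothly to $M$, with hyperbolic new equilibria, in such a way that almost every trajectory of every $C^1$-close field enters the interior of $U$.
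\end{lemma}

\begin{proof}
Every component of $M\setminus\operatorname{int}U$ has non-empty boundary. So this manifold has a non-negative Morse function which vanishes exactly on $\partial U$, is regular there, and has no interior local minimum~\cite[Theorem~8.1]{Mi}. Extend the field by the negative gradient, interpolating in a collar. For a $C^1$-close field, a trajectory which never enters $U$ converges to the continuation of a critical point. The stable manifolds of these points have positive codimension.
\end{proof}

\subsection{Spectral and topological tools}

We use three standard facts.

\emph{Fredholm determinants}~\cite[Chapter~3]{Si}. If $D$ is a trace class operator on a Hilbert space, its non-zero eigenvalues are the reciprocals of the zeros of $\sum_{m\ge0}(-z)^m\tr(\wedge^mD)$.

\emph{Hennion's theorem}~\cite{He}. Suppose that the unit ball of a Banach space is relatively compact for a weaker norm $\|\cdot\|_0$. If $\|\cL^kX\|\le2^{-k}\|X\|+C_k\|X\|_0$ for all $k$ and $X$, the essential spectral radius of $\cL$ is at most $1/2$.

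\emph{The Poincar\'e--Miranda theorem}. A continuous map from a box in $\RR^m$ to $\RR^m$ has a zero if, for each $i$, its $i$th component has opposite signs on the $i$th pair of opposite faces.

\section{An attracting cycle of renormalization}\label{sec:cycle}

We study the operator
\begin{equation}\label{eq:R}
\cR F(y)=s^{-1}(F\circ g\circ F)(-s^\rho y).
\end{equation}
It is defined so that $(\cR F\circ g)(x)=s^{-1}(F\circ g)^2(sx)$. Let $\cH$ be the Hilbert space of real power series $f=\sum f_iy^i$ with
\[
\|f\|^2=\om^4f_0^2+\sum_{i\ge1}100^if_i^2<\infty.
\]
We only consider functions $F$ close to $v-y$ with $\log v\in[-1/3,4/3]$. For these, $F\circ g\circ F$ is holomorphic and uniformly bounded on $|y|\le1/10$. So $\cR F\in\cH$ depends analytically on $F$, $\rho$ and $\om$.

\begin{proposition}\label{pr:cycle}
For every sufficiently small $\om_0>0$ there are $\om$ and $\rho<1$, with $|\om-\om_0|\le\om_0^{5/2}$ and $\rho=1+O(\om^3)$, for which $\cR$ has a periodic orbit $(F_k)_{k\in\ZZ/n\ZZ}$ with the following properties.
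\begin{enumerate}
\item The numbers $v_k=F_k(0)$ satisfy $\log v_k\in[-1/3,4/3]$, and
\begin{equation}\label{eq:affine}
F_k(y)=v_k-\frac{v_k}{g(v_k)}\,y+O(s),\qquad |y|<10.
\end{equation}
\item The spectral radius of $D\cR^n(F_0)$ on $\cH$ is less than $1$.
\end{enumerate}
\end{proposition}

We will see that $D\cR$ contracts three-dimensional volumes. The two parameters $\rho$ and $\om$ are used to make the traces of $D\cR^n$ and $\wedge^2D\cR^n$ vanish.

\subsection{Reduction to a recurrence}

Write $\rho=1+b\om^3$ with $|b|\le1$. For $v=e^t$ set
\[
\Psi(t)=\log\frac{v}{g(v)}=-b\om^3t-\log\cos\om t,\qquad
\Phi(t)=2\Psi(t)+\log g'(v)=\Psi(t)+\log(1-\Psi'(t)).
\]

\begin{lemma}\label{le:lift}
To each cyclic sequence $t_k\in[-1/3,4/3]$ one can associate functions $F_k$ which satisfy $F_k(0)=v_k=e^{t_k}$ and \eqref{eq:affine}, and numbers $\hat e_k=O(s/\om^2)$, all continuous in $(t_k)$, $b$ and $\om$, such that $\cR F_k=F_{k+1}$ if and only if
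\begin{equation}\label{eq:rec}
\Psi(t_{k+1})=\Phi(t_k)-\pi b\om^2+\om^2\hat e_k/2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi_k$ be holomorphic on $|y|<10$, real on the real axis and bounded by $\sqrt s$, with $\psi_k(0)=\psi_k'(0)=0$. Put
\[
F_k=v_k-A_ky+\psi_k,\qquad A_k=\frac{v_k+\psi_k(g(v_k))-sv_{k+1}}{g(v_k)},
\]
so that $\cR F_k(0)=v_{k+1}$. Replace each $\psi_{k+1}$ by the part of $\cR F_k$ of order at least two. By \eqref{eq:R} and Cauchy's estimates, this operation on $(\psi_k)$ has size and Lipschitz constant $O(s^{2\rho-1})=O(s)$. At its unique fixed point, $\cR F_k-F_{k+1}$ is a multiple of $y$. It vanishes exactly when
\[
A_{k+1}=s^{\rho-1}A_k\big(A_k-\psi_k'(g(v_k))\big)g'(v_k).
\]
Take logarithms and use $\log A_k=\Psi(t_k)+O(s)$ and $\log s^{\rho-1}=-\pi b\om^2$.
\end{proof}

The functions $\om^{-2}\Psi$ and $\om^{-2}\Phi$ are analytic in $(t,b,\om)$, including at $\om=0$. Put $\tau=t-b\om$. Up to additive constants and errors $O(\om^3)$, they are equal to
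\[
\frac{\tau^2}2+\frac{\om^2\tau^4}{12}\qquad\text{and}\qquad
\frac{(\tau-1)^2}2+\frac{\om^2}{12}(\tau-1)(\tau^3-3\tau^2-9\tau-9).
\]
We subtract their minima and extract analytic square roots on a large disc. This gives
\[
\om^{-2}\Psi=m_1+p^2/2,\qquad \om^{-2}\Phi-\pi b=m_2+H(p)^2/2,
\]
where $p=\tau+\om^2\tau^3/12+O(\om^3)$ is a new coordinate and
\begin{equation}\label{eq:H}
H(p)=1-p+\frac{\om^2}4(p^2+3p+3)+O(\om^3),\qquad
H\circ H(p)=p+\om^2(1-2p)+O(\om^3).
\end{equation}
We use $\Delta=m_2-m_1=-\frac12-\pi b+O(\om)$ as a parameter in place of $b$. It will be very small, so $b$ is close to $-1/(2\pi)$ and $\rho<1$. Equation \eqref{eq:rec} now reads
\begin{equation}\label{eq:rec2}
p_{k+1}^2=H(p_k)^2+2\Delta+e_k,\qquad\text{with } e_k=\hat e_k.
\end{equation}

\subsection{Traces}

For $F_k$ as in Lemma~\ref{le:lift}, let $D_k=D\cR(F_k)$ and $\tau_m=\tr\wedge^m(D_{n-1}\cdots D_0)$.

\begin{lemma}\label{le:trace}
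Assume that $n=O(\om^{-2})$. Then $\sum_{m\ge3}2^m|\tau_m|<1$. Moreover:
\begin{enumerate}
\item if $|\Psi'(t_k)|\ge\om^{13}$ for all $k$, then $\tau_1$ has the sign of $\prod_k\Psi'(t_k)$;
\item if $|\Phi'(t_k)|\ge\om^{13}$ for all $k$, then $\tau_2$ has the sign of $\prod_k\Phi'(t_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the index $k$. We have $Df(y)=s^{-1}(Bf)(-s^\rho y)$, where
\[
Bf=f\circ g\circ F+\big((F\circ g)'\circ F\big)\,f.
\]
On $|y|\le1/10$ we have $B1=1+(F\circ g)'\circ F=O(\om^2)$. By the choice of the norm, $|Bf|\le C\|f\|$ on this disc. Hence, in the orthonormal basis obtained from the monomials, the rows of $D$ have norms at most
\[
r_0=C\om^2/s,\qquad r_i=C(Cs)^{i-1}\quad(i\ge1).
\]
The trace norm of $\wedge^mD$ is at most the $m$th elementary symmetric function $\sigma_m$ of the $r_i$. Since $r_0r_1r_2=O(\om^2)$, we get $\sum_{m\ge3}2^m\sigma_m=O(\om^2)$. As $|\tau_m|\le\sigma_m^n$, the first claim follows.

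For $m=1,2$, the same bounds give $s\wedge^mD=P+O(s)$ in trace norm. Here $\|P\|=O(1)$, and the range of $P$ lies in the line spanned by $1$ if $m=1$, and by $1\wedge y$ if $m=2$. We compute $\gamma=\tr P$. Up to $O(s)$, and with $g$ and its derivatives evaluated at $v$,
\[
B1=(1-Ag')+A^2g''y+\cdots,\qquad By=g-2Ag'y+\cdots,\qquad A=v/g.
\]
For $m=1$ this gives $\gamma=1-Ag'+O(s)=\Psi'(t)+O(s)$. For $m=2$, $\gamma/s$ is the upper left $2\times2$ minor of $D$, so
\[
\gamma=s^{\rho-1}\big(2Ag'(1-Ag')+A^2gg''\big)+O(s)=s^{\rho-1}Ag'\,\Phi'(t)+O(s),
\]
where $s^{\rho-1}Ag'=1+O(\om^2)$.

In both cases $P_jP_i=\gamma_jP_i$. Expand the trace of $\prod(P_k+O(s))$. Under the stated hypothesis, a term with $i$ error factors is at most $(Cs\om^{-26})^i\prod|\gamma_k|$. Since $(1+Cs\om^{-26})^n\to1$, we obtain $s^n\tau_m=(1+o(1))\prod\gamma_k$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:cycle}}

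We look for a solution of \eqref{eq:rec2} which passes very close to $p=0$, where $\Psi'=0$, and to $H(p)=0$, where $\Phi'=0$. When $\Delta=e_k=0$, the equation says that $p_{k+1}=\pm H(p_k)$. We start at $0$ and use the minus sign exactly once.

\subsubsection{An approximate cycle}

Take $\Delta=0$, write $H^k$ for iterates, and let
\[
J_N(\om)=H^{4N}(0)+H^{-2N}(0).
\]
By \eqref{eq:H}, $H^2$ is an Euler step of length $\om^2$ for the equation $\dot p=1-2p$. Therefore
\[
J_N(\om)=J(N\om^2)+O(\om),\qquad J(\kappa)=1-\tfrac12(e^{-4\kappa}+e^{2\kappa}).
\]
This holds also for complex $\om$ with $N\om^2$ near $\kappa_*=\frac12\log\frac{1+\sqrt5}2$, which is a simple zero of $J$. Since $J_{N+1}-J_N=O(\om^2)$, we can fix $N$ with $N\om_0^2=\kappa_*+O(\om_0)$ and $J_N(\om_0)=O(\om_0^2)$. Cauchy's estimate gives $J_N'(\om)=2N\om J'(N\om^2)+O(1)$ near $\om_0$. So $J_N$ has opposite signs, and modulus at least $\om_0^{3/2}/C$, at the two points $\om_0\pm\om_0^{5/2}$.

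Put $n=6N$. Let $\bar p_k=H^k(0)$ for $0\le k<4N$ and $\bar p_k=H^{k-n}(0)$ for $4N\le k<n$. As $(e^{2\kappa_*}-1)/2=0.309\ldots$, the even terms lie in $[-0.31,0.31]$ and the odd terms in $[0.69,1.31]$. The even terms increase by about $\om^2$ at a time near $0$, so
\begin{equation}\label{eq:away}
|\bar p_k|\ge\om^2/2\quad(k\ne0),\qquad |H(\bar p_k)|\ge\om^2/2\quad(k\ne n-1).
\end{equation}

\subsubsection{The exact cycle}

Consider the box
\[
|\om-\om_0|\le\om_0^{5/2},\qquad|\Delta|\le\om_0^{15},\qquad
|\xi|,|\zeta|\le\om_0^{10},\qquad|e_k|\le\om_0^{20}\quad(0\le k<n).
\]
To a point of the box we associate a sequence $(p_k)$ as follows. Set $p_0=\xi$ and solve the first equation of \eqref{eq:rec2} forward for $0\le k\le4N-2$. Set $p_{n-1}=H^{-1}(\zeta)$ and solve it backward for $4N\le k\le n-2$. In both cases give $p_{k+1}$ and $H(p_k)$ the same sign. By \eqref{eq:away} and induction, each step differs from the unperturbed one by $O(\om^{13})$. Since $|H'|=1+O(\om^2)$ and $n=O(\om^{-2})$, the sequence is well defined and continuous on the box, and $p_k=\bar p_k+O(\om^{10})$. In particular the corresponding $t_k$ lie in $[-1/3,4/3]$, and Lemma~\ref{le:lift} provides $F_k$ and $\hat e_k$.

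Each of the following functions has opposite signs on the two faces of the indicated variable:
\[
\begin{array}{c|l}
e_k& e_k-\hat e_k\\
\Delta& \xi^2-\zeta^2-2\Delta-e_{n-1}\\
\om& p_{4N}+\big(H(p_{4N-1})^2+2\Delta+e_{4N-1}\big)^{1/2}\\
\xi&\tau_1\\
\zeta&\tau_2.
\end{array}
\]
This is clear for the first two. The third equals $J_N(\om)+O(\om^{10})$. For the last two use Lemma~\ref{le:trace} and \eqref{eq:away}, together with $\Psi'=(1+o(1))\om^2p$ and $\Phi'=-(1+o(1))\om^2H(p)$.

By the Poincar\'e--Miranda theorem, these functions have a common zero. At this point all the equations \eqref{eq:rec2} hold, so $(F_k)$ is a periodic orbit. Also $\tau_1=\tau_2=0$. By Lemma~\ref{le:trace}, the Fredholm determinant of $D\cR^n(F_0)$ has no zero in $|z|\le2$. This proves the proposition.\qed

\medskip
Put $R=1/(10s)$. The identity $F_{k+1}=\cR F_k$ extends each $F_k$ analytically to $[-3R,3R]$. By the chain rule and \eqref{eq:affine},
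\begin{equation}\label{eq:slope}
F_k'=-1+O(\om^2)\quad\text{on }[-3R,3R].
\end{equation}

\section{Robustly renormalizable flows}\label{sec:flows}

We fix $\om$, $\rho$ and $(F_k)$ given by Proposition~\ref{pr:cycle}. The value of $\om_0$ will be specified in Subsection~\ref{sec:choice}, by a condition which does not involve the present section.

\subsection{Stability among two-dimensional maps}

In this subsection constants may depend on $\om$, except for $C_0$. Let $\DD=\{w\in\CC:|w|\le R\}$, and let $\cB$ be the closure of the polynomial maps in $C^{5/4}(\DD,\RR^2)$. It contains all $C^{1.3}$ maps. We write $\|\cdot\|$ for its norm and $\|\cdot\|_0$ for the uniform norm. Set
\[
E(\theta,x)=e^{i\theta}x^\nu,\qquad\Lambda=\operatorname{diag}(1,s^{-1}),\qquad
\hR T(w)=\Lambda\,(T\circ E\circ T)(-s^\rho w).
\]
The maps $T_k(w)=(0,F_k(\Re w))$ form a periodic orbit of $\hR$. We write $\hR_{\nu'}$ for the operator associated with a nearby exponent $\nu'$.

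\begin{proposition}\label{pr:stable}
For every $\eps>0$ there is $\eps'>0$ such that, if $|\nu'-\nu|<\eps'$ and $\|T-T_0\|<\eps'$, then $\hR_{\nu'}^kT$ is defined and $\|\hR_{\nu'}^kT-T_k\|<\eps$ for all $k\ge0$.
\end{proposition}

\begin{proof}
\emph{Symmetries.} The operator $\hR$ commutes with the transformations
\[
T=(\Theta,Z)\longmapsto\big(\Theta(e^{i\beta+\lambda\nu}w)-\beta,\ e^{-\lambda}Z(e^{i\beta+\lambda\nu}w)\big),\qquad(\beta,\lambda)\in\RR^2.
\]
Applying them to $T_0$, for small $(\beta,\lambda)$, gives a smooth surface $\mathcal S_\nu$ of fixed points of $\hR^n$. Let $V$ be its tangent plane at $T_0$. An element $X=(X^1,X^2)$ of $V$ has constant first component. The map $X\mapsto(X^1,\partial_{\Im w}X^2(0))$ is an isomorphism from $V$ to $\RR^2$, since it sends the two generators to $(-1,-F_0'(0))$ and $(0,-\om F_0'(0))$. By Proposition~\ref{pr:cycle}(2) and the implicit function theorem, the cycle $(F_k)$ persists for $\nu'$ near $\nu$. We thus get nearby surfaces $\mathcal S_{\nu'}$ of fixed points of $\hR_{\nu'}^n$.

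\emph{Two estimates.} Let $S$ be $C^3$-close to $T_k$, let $T=S+X$ be close to $T_k$ in $\cB$, and put $\chi_T(w)=E(T(-s^\rho w))$. Then $\|D\chi_T\|_0\le C_0s$ for an absolute constant $C_0$, and
\[
\hR T-\hR S=\Lambda\Big(X\circ\chi_T+\big(S\circ E\circ(S+X)-S\circ E\circ S\big)(-s^\rho\,\cdot\,)\Big).
\]
In the $C^{5/4}$ norm of this expression, the H\"older seminorm of $DX$ appears with a coefficient at most an absolute constant times $s^{-1}s^{5/4}$. All other terms are bounded by $C\|X\|_{C^1}$. By interpolation, and uniformly for $\nu'$ near $\nu$,
\begin{equation}\label{eq:LY}
\|\hR_{\nu'}T-\hR_{\nu'}S\|\le\tfrac12\|X\|+C\|X\|_0.
\end{equation}
The formal derivative
\[
\cL_kX=\Lambda\Big(X\circ\chi_{T_k}+\big(D(T_k\circ E)(T_k)\cdot X\big)(-s^\rho\,\cdot\,)\Big)
\]
satisfies the same inequality and is bounded on $C^0$. By the mean value theorem,
\begin{equation}\label{eq:weak}
\|\hR_{\nu'}T-\hR_{\nu'}S-\cL_kX\|_0=o(\|X\|)\quad\text{as }(\nu',S,T)\to(\nu,T_k,T_k).
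\end{equation}

\emph{The spectrum.} The operator $\cL=\cL_{n-1}\cdots\cL_0$ is the identity on $V$. By Hennion's theorem, its essential spectral radius is at most $1/2$. We claim that its spectral radius on $\cB/V$ is less than $1$.

First consider the closed invariant subspace $\cB_1$ of maps $(0,f(\Re w))$. There $\cL_k$ acts as $D\cR(F_k)$. If $f$ is a polynomial, its iterates tend to zero in $\cH$ by Proposition~\ref{pr:cycle}(2). They then tend to zero uniformly on $[-R,R]$, because $D\cR(F_k)f$ depends only on the values of $f$ on $[-5,5]$. By the linear form of \eqref{eq:LY}, they tend to zero in $\cB$. So the spectral projection of $\cL|_{\cB_1}$ for the eigenvalues of modulus at least $1$ vanishes on a dense set, and there are no such eigenvalues.

Now complexify, and suppose that $\cL X=\mu X+X_*$ with $|\mu|\ge1$ and $X_*\in V$. On first components, $\cL$ acts by composition with a contraction. Differentiating gives $DX^1=0$. After subtracting an element of $V$, we may assume that $X^1=0$ and $\partial_{\Im w}X^2(0)=0$. The map $\chi_{T_k}$ depends only on $\Re w$. Hence, whenever $X^1=0$,
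\[
\frac{\partial_{\Im w}(\cL_kX)^2(w)}{F_{k+1}'(\Re w)}
=\frac{(\partial_{\Im w}X^2)(-s^\rho w)}{F_k'(-s^\rho\Re w)}.
\]
So $\cL X$ satisfies the same two normalizations as $X$, which forces $X_*=0$. The continuous function $\kappa=\partial_{\Im w}X^2/F_0'$ then satisfies $\kappa((-s^\rho)^nw)=\mu\kappa(w)$ and $\kappa(0)=0$. Thus $\kappa=0$. This means that $X\in\cB_1$, so $X=0$, and the claim follows.

Consequently $\cB=V\oplus W$, where $\|\cL_{k-1}\cdots\cL_0X\|\le C\vartheta_0^k\|X\|$ for all $X\in W$ and some $\vartheta_0<1$.

\emph{Nonlinear stability.} By the inverse function theorem in $V$, every $T$ near $T_0$ can be written as $S+X$ with $S\in\mathcal S_{\nu'}$ and $X\in W$. Moreover $\|X\|\le C_1\operatorname{dist}(T,\mathcal S_{\nu'})$. Let $X_k=\hR_{\nu'}^kT-\hR_{\nu'}^kS$ and fix a large multiple $m$ of $n$. By \eqref{eq:LY} and \eqref{eq:weak}, $\|X_k\|_0\le(C\vartheta_0^k+o(1))\|X\|$ for $k\le m$. Using \eqref{eq:LY} again,
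\[
\|X_m\|\le\Big(2^{-m}+C\sum_{k<m}2^{k-m}\vartheta_0^k+o(1)\Big)\|X\|\le\frac{\|X\|}{2C_1},
\]
if $m$ is large and $(\nu',T)$ is close enough to $(\nu,T_0)$. Since $\hR_{\nu'}^mS=S$, the decomposition $\hR_{\nu'}^mT=S'+X'$ satisfies $\|X'\|\le\|X\|/2$ and $\|S'-S\|\le C\|X\|$. The displacements of $S$ are therefore summable, and the argument can be repeated indefinitely.
\end{proof}

\subsection{The vector fields}\label{sec:field}

We start with $Y_\nu$ on a neighborhood of $\cC$ and denote the origin by $\sigma$. A trajectory which enters $\cC$ at $(z,e^{i\theta})$, with $z\ne0$, leaves it through the top or the bottom disc at $w=E(\theta,|z|)$. For $j\ge0$ put
\[
z_j=s^{2+j/2},\qquad \theta_j=0\ \text{ for $j$ even},\qquad\theta_j=\pi\ \text{ for $j$ odd}.
\]
The \emph{coordinates of index $j$} are $(\vartheta,x)$ on the lateral boundary of $\cC$ and $\tilde w$ on the disc $\{z=(-1)^j\}$, where
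\[
\theta=\theta_j+\vartheta,\qquad z=(-1)^jz_jx,\qquad w=e^{i\theta_j}z_j^\nu\,\tilde w.
\]
For $x>0$ the passage through $\cC$ reads $\tilde w=E(\vartheta,x)$. Even indices describe the upper side of the stable manifold and odd indices the lower side.

Let $\eps=s^{10}$. We attach to $\cC$ two disjoint flow tubes in $\RR^3$, one for $j=0$ and one for $j=1$. They carry the discs $\{|\tilde w|\le2R\}$ back to the lateral boundary by the maps
\[
\tilde w\longmapsto(\vartheta,x)=\big(\pm\eps''\Im\tilde w,\ F_0(\Re\tilde w)\big).
\]
Here $\eps''>0$ is so small that Proposition~\ref{pr:stable} applies. By \eqref{eq:slope} these maps are embeddings, and their images are disjoint. The signs are chosen to match orientations, so the tubes exist. We obtain a smooth vector field $G_0$ on a neighborhood of the union of $\cC$ and the tubes.

Let $G$ be sufficiently $C^2$-close to $G_0$. We use the chart of Lemma~\ref{le:lin}, and \emph{from now on $\nu,\rho,\om,s$ and the quantities derived from them refer to $G$}. We keep $R$, $\eps$ and the $F_k$ unchanged. The relations \eqref{eq:affine}, \eqref{eq:slope} and $\rho<1$ remain valid, and $|\om-\om_0|\le2\om_0^{5/2}$. The transitions $T^0,T^1$ along the tubes are $C^{1.3}$-bounded and $C^1$-close to those of $G_0$, so they are close to $T_0$ in $\cB$.

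Let $\Pi$ be the resulting return map on the lateral boundary, and put $T^{j+2}=\hR T^j$. By Proposition~\ref{pr:stable} and induction, in the coordinates of index $j$ we have
\begin{equation}\label{eq:return}
\Pi^{2^{\lfloor j/2\rfloor}}(\vartheta,x)=T^j(E(\vartheta,x)),\qquad
\|T^j-T_{\lfloor j/2\rfloor}\|<\eps,
\end{equation}
for all $\vartheta$ and $0<x\le R$. \emph{All these $2^{\lfloor j/2\rfloor}$ turns use the tube on the side $(-1)^j$.} Indeed, the intermediate point $T^j(-s^\rho\tilde w)$ in the definition of $T^{j+2}$ has second coordinate in $[1/2,5]$.

Consider the set
\[
\Sigma=\{|z|\le z_0/2\}\cup\{|\theta-\pi|\le\eps,\ |z|\le z_0\}\cup\{|\theta|\le\eps,\ |z|\le10z_0\}.
\]
By \eqref{eq:slope}, $\Pi$ maps $\Sigma\cap\{z>0\}$ into $\{|\theta|<\eps,\ |z|<9.5z_0\}$. It maps $\Sigma\cap\{z<0\}$ into $\{|\theta-\pi|<\eps,\ |z|<0.6z_0\}$; here we use that $|g(x)|\le C\om s^{-1/2}$ for $0<x\le10s^{-1/2}$.

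For $G_0$, let $\Omega$ be the closure of the union of the forward trajectories of points of $\Sigma$. It is compact and forward invariant, and it contains $\sigma$ in its interior. Each of its trajectories converges to $\sigma$ or crosses the interior of $\Sigma$, and so enters the interior of $\Omega$. Hence the maximal invariant subset of $\Omega$ is asymptotically stable. By~\cite{Wi}, it lies in the interior of a trapping region $U\subset\operatorname{int}\Omega$. By compactness, the following holds for every $G$ close to $G_0$:
\begin{equation}\label{eq:meets}
\text{every forward trajectory in $U$ converges to $\sigma$ or meets $\Sigma$.}
\end{equation}

\section{Descent through the scales and a wandering trap}\label{sec:trap}

\subsection{Steps}

Let $c\in(0,1/20)$ be a small constant, independent of $\om$, to be fixed after Lemma~\ref{le:moves}. Put
\[
u_c=\log(1/c),\qquad\delta=\om^{1/10}.
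\]
Let $\Sigma^*$ be the set of points of $\Sigma$ with $z\ne0$ and with $\theta$ at distance less than $\eps$ from $\{0,\pi\}$. To each of them we attach the following data.
\begin{itemize}
\item Its \emph{index} is the unique $j\ge0$ such that $x=(-1)^jz/z_j\in(c,c/s]$.
\item Its \emph{position} is $u=L-\log x\in[-L+u_c,L+u_c)$. Thus $g(x)=x^\rho\sin\om u$.
\item Its \emph{depth} is $r=-\log|z|$, which equals $u+jL$ up to a fixed additive constant.
\item It is \emph{settled} if $|\theta-\theta_j|<\eps$, and \emph{fresh} otherwise.
\end{itemize}
A \emph{step} is the application of \eqref{eq:return} to a point of index $j$. If the new coordinate $x'$ is positive, the image stays on the same side and is settled. If $x'<0$, it \emph{crosses} to the other side and is fresh. If $x'=0$, the trajectory converges to $\sigma$. By \eqref{eq:slope}, with $v=v_{\lfloor j/2\rfloor}$,
\begin{equation}\label{eq:step}
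x'=v\mp(1+O(\om^2))\,x\sin\om u+O(s^8).
\end{equation}
The upper sign is for settled points and the lower sign for fresh ones.

A curve in $\Sigma^*$ is \emph{admissible} if it is a $C^1$ graph $\theta=\theta(r)$ with $|d\theta/dr|\le s^5$. Along such a curve, and for $u\notin[\delta,2]$, we get from \eqref{eq:slope} and \eqref{eq:return} that
\begin{equation}\label{eq:der}
\frac{dx'}{dx}=\mp(1+O(\om^2))(\sin\om u-\om\cos\om u),\qquad\Big|\frac{dx'}{dx}\Big|\ge\frac\om2.
\end{equation}
The excluded interval contains the fold. Since the derivative of the new angle with respect to $x$ is $O(\eps)$, these steps preserve admissibility. The \emph{stretch} of a step, or of several consecutive steps, is the modulus of the derivative of the final depth with respect to the initial one. For one step it equals $|dx'/dx|\,x/|x'|$. All our bounds on stretches hold along every admissible curve.

The model for a step is
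\[
a(u)=u-\log|\sin\om u|,\qquad a'(u)=1-\om\cot\om u.
\]
We write $a^2=a\circ a$. Note that
\begin{equation}\label{eq:a}
a(u)=u+\ell-\log|u|+o(1)\quad\text{for }u=O(\ell).
\end{equation}

\begin{lemma}\label{le:moves}
\begin{enumerate}[(a)]
\item From a position $u\le-\delta$, a settled point stays on its side and a fresh point crosses. The depth increases by $a(u)-u+O(\om^2)$ and the stretch is at least $1-O(\om^2)$. The constants do not depend on $c$.
\item A fresh point with position $u\ge\delta$ crosses after exactly two steps, which increase the depth by $a^2(u)-u+O(\om^2)$. If $u>2$, the stretch of the pair is at least $(1-O(\om^2))(1-1/u)^2$, and that of the first step is at least $1/C$.
\end{enumerate}
In all these steps $|x'|\ge\om^2x$.
\end{lemma}

\begin{proof}
In (a) we have $x\ge e^L$, so $v$ is negligible in \eqref{eq:step}, and the claims follow from \eqref{eq:step} and \eqref{eq:der}.

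In (b), let $x_1,x_2$ be the next two coordinates and let $u_1=L-\log x_1$. Up to negligible errors, and with $K,K_1=1+O(\om^2)$,
\[
x_1=v+Kx\sin\om u,\qquad
x_2=-KK_1\,x\sin\om u\,\sin\om u_1+v(1-K_1\sin\om u_1).
\]
Since $x\sin\om u\ge c/2$, we have $u_1=a(u)+O(\om^2)+O(1/x_1)$. In particular $u_1\ge\ell/2$. The function $\om\cot\om u_1=\om\tan(\om\log x_1)$ and its derivative in $u_1$ are always $O(1)$. If $x_1<\om^{-2}$, they are $O(\om^2(1+|\log x_1|))$ and $O(\om^2)$ respectively. Treating the cases $x_1\ge\om^{-2}$ and $x_1<\om^{-2}$ separately, we find
\[
\sin\om u_1=(1+O(\om^2))\sin\om a(u),\qquad\om\cot\om u_1\le1/u+O(\om^2).
\]
The last term of $x_2$ is $O(\om^2(1+\log^2x_1))$, while the first has modulus at least $\sqrt{x_1}/C$. Hence
\[
x_2=-(1+O(\om^2))\,x\sin\om u\,\sin\om a(u).
\]
The claims now follow from \eqref{eq:der}.
\end{proof}

We have $a(u)-u\ge\om^2(u+L)^2/2$ for $-L<u<0$, and $u+L\ge u_c$. We fix $c$ so small that
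\begin{equation}\label{eq:gain}
\text{a step of type (a) increases the depth by at least }\om^2(u+L)^2/4.
\end{equation}

\subsection{Shuttles}

Take a fresh point of index $j$ with position $u\le-\delta$. It crosses at once. Its depth then corresponds to the position $y=a(u)+L+O(\om^2)$ for the index $j-1$, and $u_c\le y\le L+2\ell$. If $y<L+u_c$, it crosses back by Lemma~\ref{le:moves}(b). Otherwise its index is $j+1$ and it crosses back by Lemma~\ref{le:moves}(a); in this case both the gain in depth and $a^2(y)-y$ are $O(\om^2\ell^2)$.

In either case we return to a fresh point of index $j$, with position $\Gamma(u)+O(\om^2\ell^2)$, where
\[
\Gamma(u)=a^2(a(u)+L)-L.
\]
We call this a \emph{round}. A \emph{shuttle} is a sequence of rounds, continued until the position exceeds $-\delta$. The map $\Gamma$ is increasing on $[-L+2,0)$. So, by \eqref{eq:a},
\begin{equation}\label{eq:end}
\text{a shuttle ends at a fresh point with position in }(-\delta,\,1.1\ell+1).
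\end{equation}

\begin{lemma}\label{le:shuttle}
\begin{enumerate}
\item Each round advances the position by at least $1/C$. Thus a shuttle has $O(1/\om)$ steps.
\item We have $\ell^{-C}\le(\Gamma^k)'(u)\le\ell^C$ whenever $u\ge-L+2$ and $u,\dots,\Gamma^{k-1}(u)\le-1$.
\item If $u_{i+1}=\Gamma(u_i)+O(\om^{3/2}\ell)$ and $-L+3\le u_i\le-2$ for $0\le i<k$, then $u_k=\Gamma^k(u_0)+O(\om^{2/5})$.
\item Every initial part of a shuttle has stretch at least $\ell^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d(u)=\min\{u+L,-u\}\le L/2$. We have
\[
\Gamma(u)-u\ge C^{-1}\log\big(L/d(u)\big).
\]
This gain comes from the first application of $a$ if $u\ge-L/2$, and from the second otherwise. Item (1) follows. The formula for $a'$ gives $|\log\Gamma'(u)|\le C/d(u)$ for $u\le-1$. An orbit of $\Gamma$, or the sequence of positions of a shuttle, has at most $C(1+2^i/\log(L/2^i))$ points with $2^i\le d<2^{i+1}$. Summing over $1\le2^i\le L/2$, we get
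\[
\sum_{u_i\le-1}\frac1{d(u_i)}=O(\log\ell).
\]
This proves (2), and together with Lemma~\ref{le:moves} it proves (4). For (3), argue by induction on $k$ and use (2) in the telescoping sum
\[
u_k-\Gamma^k(u_0)=\sum_{i<k}\big(\Gamma^{k-i-1}(u_{i+1})-\Gamma^{k-i-1}(\Gamma(u_i))\big)=O(\om^{1/2}\ell^{C}).\qedhere
\]
\end{proof}

\subsection{The trap}\label{sec:choice}

There are arbitrarily small values of $\om$ for which
\begin{equation}\label{eq:choice}
\Gamma^k(-L+1.5\ell)=0\quad\text{for some }k.
\end{equation}
Indeed, otherwise the first $k$ with $\Gamma^k(-L+1.5\ell)\ge0$ would be a locally constant function of $\om$ near $0$, hence constant. But it tends to infinity as $\om\to0$, because $\Gamma(u)-u=O(\ell)$ for $u\le-1$.

\emph{We take for $\om_0$ a sufficiently small solution of \eqref{eq:choice}.} We write $\Gamma_0,L_0,\ell_0$ for the corresponding objects.

\begin{proposition}\label{pr:trap}
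A fresh point of index $j$ with position in $[\delta,1.15\ell]$ is carried, by two steps and a shuttle, to a fresh point of index $j+1$ with position in $(\delta,1.15\ell)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:moves}(b) and \eqref{eq:a}, two steps lead to a fresh point of index $j+1$ with position $u_0\in-L+[1.8\ell,3.2\ell]$. Let $u_i$ be the successive positions of its shuttle. By \eqref{eq:end}, we only need to show that the last one exceeds $\delta$.

Put $\tilde u_i=(\om/\om_0)u_i$. Since $\om/\om_0=1+O(\om^{3/2})$ and $\om_0\tilde u_i=\om u_i$, we have $\tilde u_{i+1}=\Gamma_0(\tilde u_i)+O(\om^{3/2}\ell)$. Let $u_*=-L_0+1.5\ell_0$, so that $\Gamma_0^k(u_*)=0$. By \eqref{eq:a},
\[
\Gamma_0(u_*)=-L_0+3.5\ell_0-O(\log\ell),\qquad\Gamma_0^{k-1}(u_*)\in(-2\ell,-\ell/2).
\]
In particular $u_*+1\le\tilde u_0\le\Gamma_0(u_*)-1$. Items (2) and (3) of Lemma~\ref{le:shuttle} give
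\[
\Gamma_0^{k-1}(u_*)+\ell^{-C}\le\tilde u_{k-1}\le-\ell^{-C}.
\]
Thus $u_{k-1}<-\delta$ and there is one more round. As $\Gamma_0'\ge1/2$ on $(-2\ell,0)$, we conclude that $\tilde u_k\ge\ell^{-C}/3>2\delta$.
\end{proof}

Let $\mathcal O\subset\Sigma^*$ be the open set of fresh points with position in $(\delta,1.15\ell)$. We call a point \emph{captured} if its steps reach $\mathcal O$, and \emph{free} otherwise.

\begin{lemma}\label{le:fold}
Every point with position $u\in[\delta,2]$ is captured.
\end{lemma}

\begin{proof}
For fresh points this is Proposition~\ref{pr:trap}. A settled point crosses, by \eqref{eq:step}, at a depth corresponding to the position $a(u)+o(1)\in[\ell,1.1\ell+1]$. It then crosses back by Lemma~\ref{le:moves}(a), with a gain $o(1)$ in depth. The resulting point lies in $\mathcal O$.
\end{proof}

\section{Lebesgue measure of the free points}\label{sec:null}

\begin{proposition}\label{pr:null}
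Lebesgue almost every point of $\Sigma^*$ is captured.
\end{proposition}

By Lemma~\ref{le:fold}, all steps of a free point satisfy \eqref{eq:der}. The \emph{symbol} of a point with position outside $[\delta,2]$ records its index, whether it is fresh or settled, and whether $u<\delta$ or $u>2$. A \emph{piece} is a finite, possibly empty, sequence of consecutive steps of a free point. Its \emph{itinerary} is the sequence of its symbols, including that of its endpoint. Its \emph{weight} is the reciprocal of its stretch.

Given a class of pieces, assign to each itinerary the supremum of the weights of the pieces in the class which follow it. Add these numbers over the itineraries with a given initial symbol. The supremum of this sum over the initial symbols is the \emph{total weight} of the class.

A step is \emph{deep} if $|x'|\le\om^{20}x$. It is a \emph{jump} if it is deep or starts at a position $|u|<\delta$. We show that pieces without jumps have moderate total weight, and that jumps more than compensate for it.

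\subsection{The nearly neutral interval}

A \emph{neutral run} is a sequence of consecutive steps, of the same index, starting from settled points with $c<x<v-c/2$. There $x'=v-x+O(\om^2)\in(c/4,v-c/2)$. So a neutral run can only end at a settled point with $c/4<x'\le c$. That point has index $j+2$ and position $-L+O(1)$.

\begin{lemma}\label{le:neutral}
A neutral run of $m$ steps has weight at most $Ce^{-m\om^2/C}$.
\end{lemma}

\begin{proof}
Put $\xi=x/v$ and $t=\log v$. By \eqref{eq:affine} and \eqref{eq:return}, a step reads
\[
\xi\mapsto1-\xi+\om^2h(\xi)+O(\om^3),\qquad h(\xi)=\xi\big(t\log\xi+\tfrac12\log^2\xi\big),
\]
in the $C^1$ sense. So two steps read $\xi\mapsto\xi-\om^2q(\xi)+O(\om^3)$, where $q(\xi)=h(\xi)-h(1-\xi)$. As $t\le4/3$,
\[
\tfrac12q'(\tfrac12)=t(1-\log2)+\tfrac12\log^22-\log2<-0.04.
\]
We claim that $q>0$ on $(0,1/2)$. The function
\[
\xi(1-\xi)q''(\xi)=(1+t)(1-2\xi)+(1-\xi)\log\xi-\xi\log(1-\xi)
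\]
is strictly concave on $(0,1/2]$, vanishes at $1/2$ and tends to $-\infty$ at $0$. So $q$ is strictly concave on some interval $(0,\xi_1]$ and convex on $[\xi_1,1/2]$. The claim follows from $q(0^+)=q(1/2)=0$ and $q'(1/2)<0$.

Choose a fixed symmetric neighborhood $I$ of $1/2$ on which $q'\le-1/C$. Since $q(1-\xi)=-q(\xi)$, a double step starting outside $I$ increases $|\xi-1/2|$ by at least $\om^2/C$. Hence all but $O(\om^{-2})$ double steps start in $I$. These have derivative at least $1+\om^2/C$, and the others at least $1-C\om^2$. Finally, $x$ remains bounded away from $0$ and $\infty$, so derivative and stretch are comparable.
\end{proof}

\subsection{Pieces without jumps}

\begin{lemma}\label{le:nojump}
The pieces without jumps have total weight at most $\om^{-6}$. An infinite sequence of steps of a free point without jumps is a neutral run.
\end{lemma}

\begin{proof}
We list the possibilities for a free point whose step is not a jump.
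\begin{enumerate}[(i)]
\item \emph{Settled, with $c<x<v-c/2$.} A neutral run begins. If it ends, we are in case (ii). By Lemma~\ref{le:neutral}, the sum of the weights over all lengths is $O(\om^{-2})$.

\item \emph{Settled, with $u\le-\delta$.} Steps of type (a) follow until the position lies in $(-\delta,1.2\ell)$. By \eqref{eq:gain}, each of them decreases $1/(u+L)$ by at least $\om^2/5$. So there are $O(\om^{-2})$ of them and the weight is $O(1)$. Then comes a jump, or a step of type (iii) which crosses.

\item \emph{Settled, with $u>2$ and $x\ge v-c/2$.} By \eqref{eq:step} and \eqref{eq:der}, the step has weight $O(1)$ and $x'<c$. It is not deep, so it increases the depth by less than $20\ell$. It leads to a fresh point, or to case (ii).

\item \emph{Fresh.} After at most one pair of steps of type (b), of weight $O(1)$, we have a fresh point with position at most $u_c+1$. A shuttle follows, possibly empty, with $O(1/\om)$ steps and weight at most $\ell^C$. By \eqref{eq:end} and Proposition~\ref{pr:trap}, it ends at a position $|u|<\delta$, since the point is free. So the next step is a jump.
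\end{enumerate}
Thus a piece without jumps consists of at most one run of each of the types (i), (ii) and (iv), and at most two steps of type (iii). Given the initial symbol, the lengths of the runs determine the itinerary up to a bounded number of choices. The total weight is therefore $O(\om^{-2}\cdot\om^{-2}\cdot\om^{-1}\ell^C)$.
\end{proof}

\subsection{From one jump to the next}

\begin{lemma}\label{le:jump}
Consider the pieces which begin with a jump and end at the point where the next jump begins. Their total weight is at most $1/2$.
\end{lemma}

\begin{proof}
By \eqref{eq:der}, a step from depth $r$ to depth $r'$ has weight at most $(2/\om)e^{r-r'}$.

Suppose that the initial jump is deep and goes from index $j$ to index $j'$. Then $j'\ge j-1$ and $r'-r\ge\max\{20\ell,(j'-j-2)L\}$. Summing over the symbol of the landing point gives $O(\om^{19})$. By Lemma~\ref{le:nojump}, these pieces contribute $O(\om^{13})$.

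Suppose now that it is not deep. Then $|u|<\delta$ and $\om^{20}<|x'|/x\le2\om\delta$, so its weight is at most $4\delta$. If it does not cross, it lands at a settled point with position in $[\ell,21\ell]$, and the next step crosses with weight $O(1)$. In both cases we reach a fresh point of index $j+1$ with position in $-L+[\ell,23\ell]$. The rest of the piece is the whole shuttle of this point, which has weight at most $\ell^C$.

By Lemma~\ref{le:shuttle}(2) and (3), two such shuttles remain within $\ell^C$ of each other until one of them passes the position $-2$. By Lemma~\ref{le:shuttle}(1), their numbers of rounds differ by at most $\ell^C$. So there are at most $\ell^C$ itineraries, and these pieces contribute at most $\delta\ell^C$. Both contributions tend to zero with $\om$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:null}]
Let $\gamma$ be a segment $\{\theta=\text{const}\}$ whose points share a symbol. We measure length on $\gamma$ by the depth. By \eqref{eq:der}, the points of $\gamma$ with a given itinerary form an arc. This arc is mapped injectively onto an admissible curve along which the depth varies by at most $2L$. So the part of the arc where the weight is at most $W$ has length at most $2LW$.

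By Lemmas~\ref{le:nojump} and~\ref{le:jump}, the free points of $\gamma$ which make more than $m$ jumps form a set of length at most $2L\om^{-6}2^{-m}$. Those which make infinitely many steps but finitely many jumps end in an infinite neutral run. They follow countably many itineraries, and form a null set by Lemma~\ref{le:neutral}. Those which reach $\{z=0\}$ are countable, by injectivity. Hence almost every point of $\gamma$ is captured. The proposition follows from Lemma~\ref{le:fold} and Fubini's theorem.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{mthm:local}]
Let $G_0$ and $U$ be as in Subsection~\ref{sec:field}, with $\om_0$ as in Subsection~\ref{sec:choice}. A $C^2$-small perturbation of $G_0$ on $U$ extends to a $C^2$-small perturbation $G$ on the whole domain of $G_0$, so the previous sections apply to it. From now on constants may depend on $\om$.

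The set of points of $U$ whose forward trajectory meets $\mathcal O$ at a positive time is open. It has full volume by \eqref{eq:meets} and Proposition~\ref{pr:null}, because $W^s(\sigma)$ is a null set and $\Pi$ is a local diffeomorphism. We show that all its points have historic behavior.

Choose a continuous function $\varphi$ supported near a cross-section of each tube. We take it so that, for all $G$ near $G_0$, its integral is at least $1$ along each turn through the upper tube, and at most $-1$ along each turn through the lower tube. By \eqref{eq:return}, if a step of index $j$ occupies the time interval $I$, then
\begin{equation}\label{eq:sign}
(-1)^j\int_I\varphi(\phi_tx)\,dt\ge2^{\lfloor j/2\rfloor}.
\end{equation}

Let $\mathsf t_j$ be the maximal flight time of the transition $T^j$. A passage through $\cC$ at depth $r$ takes time $O(r)$, so $\mathsf t_{j+2}\le2\mathsf t_j+C(j+1)$. Hence a step of index $j$ takes time at most $C2^{j/2}$.

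Suppose that the trajectory of $x$ meets $\mathcal O$. By Proposition~\ref{pr:trap}, it visits $\mathcal O$ with index $j$ for every large $j$. Between this visit and the next one it makes a bounded number of steps, with indices at most $j+2$. So it performs a step of index $j$ during an interval $I_j\subset[0,C_x2^{j/2}]$. If the time averages of $\varphi$ converged to a number $\alpha$, we would have
\[
\int_{I_j}\varphi(\phi_tx)\,dt=\alpha|I_j|+o(2^{j/2}).
\]
By \eqref{eq:sign}, the even values of $j$ give $\alpha>0$ and the odd values give $\alpha<0$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:global} and Corollary~\ref{mcor:ph}]
If $\dim M=3$, embed $U$ in a chart of $M$, extend $G_0$ by Lemma~\ref{le:complete}, and extend $\varphi$ continuously. For every $C^2$-close field, almost every trajectory enters the interior of $U$, and Theorem~\ref{mthm:local} applies. The basin of a probability measure consists of points with convergent averages, so every basin has zero volume.

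Let $\dim M=3+d$ with $d\ge1$, and let $G_1$ be the smooth field just constructed on the sphere $\mathbb S^3$. Embed $\mathbb S^3\times B^d$ in a chart of $M$, where $B^d$ is the closed unit ball of $\RR^d$. On it consider the field $(G_1(x),-Ky)$, with $K$ large compared with $\|G_1\|_{C^1}$, and extend this field to $M$ by Lemma~\ref{le:complete}.

The theory of normal hyperbolicity (\cite[Theorem~4.1]{HPS} and~\cite{Fen}) gives the following for every $C^2$-close field $G$. There is an invariant $C^2$ graph $S$ over $\mathbb S^3$, which is $C^2$-close to $\mathbb S^3\times\{0\}$ and normally contracting. Moreover, each point $x\in\mathbb S^3\times B^d$ is forward asymptotic to a point $\pi(x)\in S$, and $\pi$ is a $C^1$ submersion.

Thus $S$ is a partially hyperbolic attracting set with $E^{cu}=TS$ and hyperbolic equilibria, and it attracts almost every point of $M$. The field $G|_S$, read on $\mathbb S^3$, is $C^2$-close to $G_1$. So the averages of $\varphi$, seen as a function of the first coordinate, diverge on an open subset of $S$ of full volume. The preimage of this set under $\pi$ is open and has full volume in $\mathbb S^3\times B^d$, and the averages diverge there as well. The conclusion follows as in dimension three.
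\end{proof}

\begin{thebibliography}{99}

\bibitem{ABV} J.~F. Alves, C.~Bonatti and M.~Viana. SRB measures for partially hyperbolic systems whose central direction is mostly expanding. \emph{Invent. Math.} 140 (2000).

\bibitem{AG} M.~Andersson and P.-A. Guih\'eneuf. Historic behaviour vs.\ physical measures for irrational flows with multiple stopping points. arXiv:2010.08945.

\bibitem{APPV} V.~Araujo, M.~J. Pacifico, E.~R. Pujals and M.~Viana. Singular-hyperbolic attractors are chaotic. \emph{Trans. Amer. Math. Soc.} 361 (2009).

\bibitem{ASS} V.~Araujo, L.~Salgado and S.~Sousa. Physical measures for mostly sectionally expanding flows. arXiv:2205.04207.

\bibitem{AA} S.~Aubry and G.~Abramovici. Chaotic trajectories in the standard map. The concept of anti-integrability. \emph{Phys. D} 43 (1990).

\bibitem{Be} P.~Berger. Generic family with robustly infinitely many sinks. \emph{Invent. Math.} 205 (2016).

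\bibitem{BB23} P.~Berger and S.~Biebler. Emergence of wandering stable components. \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem{BB26} P.~Berger and S.~Biebler. $C^\infty$-Kolmogorov typicality of maps exhibiting infinitely many sinks. arXiv:2612.43810.

\bibitem{BR} R.~Bowen and D.~Ruelle. The ergodic theory of Axiom A flows. \emph{Invent. Math.} 29 (1975).

\bibitem{CL} D.~Coates and S.~Luzzatto. Persistent non-statistical dynamics in one-dimensional maps. arXiv:2302.11411.

\bibitem{CEL} P.~Collet, J.-P. Eckmann and O.~E. Lanford. Universal properties of maps on an interval. \emph{Comm. Math. Phys.} 76 (1980).

\bibitem{CV} E.~Colli and E.~Vargas. Non-trivial wandering domains and homoclinic bifurcations. \emph{Ergodic Theory Dynam. Systems} 21 (2001).

\bibitem{CT} P.~Coullet and C.~Tresser. It\'erations d'endomorphismes et groupe de renormalisation. \emph{J. Phys. Colloques} 39 (1978).

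\bibitem{Fe} M.~J. Feigenbaum. Quantitative universality for a class of nonlinear transformations. \emph{J. Stat. Phys.} 19 (1978).

\bibitem{Fen} N.~Fenichel. Asymptotic stability with rate conditions, II. \emph{Indiana Univ. Math. J.} 26 (1977).

\bibitem{Ha} P.~Hartman. On local homeomorphisms of Euclidean spaces. \emph{Bol. Soc. Mat. Mexicana} 5 (1960).

\bibitem{He} H.~Hennion. Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens. \emph{Proc. Amer. Math. Soc.} 118 (1993).

\bibitem{HPS} M.~Hirsch, C.~Pugh and M.~Shub. \emph{Invariant manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HK} F.~Hofbauer and G.~Keller. Quadratic maps without asymptotic measure. \emph{Comm. Math. Phys.} 127 (1990).

\bibitem{HKN} A.~J. Homburg, H.~Kokubu and V.~Naudot. Homoclinic-doubling cascades. \emph{Arch. Ration. Mech. Anal.} 160 (2001).

\bibitem{KS} S.~Kiriki and T.~Soma. Takens' last problem and existence of non-trivial wandering domains. \emph{Adv. Math.} 306 (2017).

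\bibitem{LR} I.~S. Labouriau and A.~A.~P. Rodrigues. On Takens' last problem: tangencies and time averages near heteroclinic networks. \emph{Nonlinearity} 30 (2017).

\bibitem{LY} R.~Leplaideur and D.~Yang. SRB measures for higher dimensional singular partially hyperbolic attractors. \emph{Ann. Inst. Fourier} 67 (2017).

\bibitem{MW} M.~Martens and B.~Winckler. Physical measures for infinitely renormalizable Lorenz maps. \emph{Ergodic Theory Dynam. Systems} 38 (2018).

\bibitem{Mi} J.~Milnor. \emph{Lectures on the $h$-cobordism theorem}. Princeton University Press, 1965.

\bibitem{Ne} S.~Newhouse. On a differentiable linearization theorem of Philip Hartman. \emph{Contemp. Math.} 692 (2017).

\bibitem{NE} \emph{Nonexistence of physical and SRB measures}. Preprint, arXiv:2612.26815.

\bibitem{Pa} J.~Palis. A global view of dynamics and a conjecture on the denseness of finitude of attractors. \emph{Ast\'erisque} 261 (2000).

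\bibitem{Pe} M.~M. Peixoto. Structural stability on two-dimensional manifolds. \emph{Topology} 1 (1962).

\bibitem{Ru} D.~Ruelle. Historical behaviour in smooth dynamical systems. In \emph{Global analysis of dynamical systems}, Inst. Phys., Bristol, 2001.

\bibitem{Sh} L.~P. Shilnikov. A case of the existence of a denumerable set of periodic motions. \emph{Soviet Math. Dokl.} 6 (1965).

\bibitem{Si} B.~Simon. \emph{Trace ideals and their applications}. 2nd ed., Amer. Math. Soc., 2005.

\bibitem{Ta94} F.~Takens. Heteroclinic attractors: time averages and moduli of topological conjugacy. \emph{Bol. Soc. Brasil. Mat.} 25 (1994).

\bibitem{Ta08} F.~Takens. Orbits with historic behaviour, or non-existence of averages. \emph{Nonlinearity} 21 (2008).

\bibitem{Tal} A.~Talebi. Non-statistical rational maps. arXiv:2003.02185.

\bibitem{Wi} F.~W. Wilson. Smoothing derivatives of functions and applications. \emph{Trans. Amer. Math. Soc.} 139 (1969).

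\end{thebibliography}

\end{document}
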